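\documentclass[journal]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}

\begin{document}

\title{Spatially-Coupled MDS Codes with a Constant Number of XORs per Bit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Maximum distance separable (MDS) array codes give the best possible protection against bursts that erase whole packets, such as node failures in distributed storage. In the known constructions, the number of operations per bit grows with the parameters of the code. Sparse-graph codes are cheaper, but they are not MDS. In this work, we show that both properties can be had at once. For all $n$ and $k$, we construct an explicit binary $[n,k]$ MDS array code, with packets of $n^{O(1)}$ bits, that is encoded, and decoded from any $k$ packets, with at most $C$ XORs per stored bit. Here $C$ is an absolute constant. We first prove a deterministic, worst-case analogue of threshold saturation: after suitable spatial coupling, two passes of a peeling decoder and one small linear system correct every erasure pattern that a dimension count on the base graph does not rule out. Applied to a superconcentrator, this gives MDS codes of constant cost with exponentially long packets. A second coupled construction then makes the packet length polynomial. In a first extension, we obtain codes within $\varepsilon$ of the Singleton bound whose packet length depends only on $\varepsilon$ and whose cost does not depend on $\varepsilon$. In a second extension, we obtain MDS codes of constant cost with optimal repair bandwidth.
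\end{abstract}

\section{Introduction and Motivation}

Low-density parity-check (LDPC) codes of bounded degree are decoded from erasures with a bounded number of XORs per bit. Spatially-coupled (SC) LDPC codes~\cite{FZ99} combine this low cost with a belief-propagation threshold that saturates to the threshold of optimal decoding on the erasure channel~\cite{KRU11}, and they approach capacity on all binary memoryless symmetric channels~\cite{KRU13}. A recent survey is~\cite{Qiu26}.

In storage systems and packet networks, erasures come in bursts that remove whole blocks of the codeword. Several authors have studied coupled codes in this setting~\cite{Iyengar10,Jule13,UlHassan14}. Aref, Rengaswamy and Schmalen~\cite{ARS18} gave a finite-length analysis of the random regular SC-LDPC ensemble. They found that the correctable burst length is limited by the coupling width, and that small stopping sets cause an error floor even when a single block is lost. They proposed the design of more structured burst-resilient codes as a research direction. The most one can ask of such a design is that it be MDS, so that any $k$ of the $n$ blocks recover $k$ blocks of data, and that it remain as cheap as an LDPC code. We ask whether this is possible.

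The known MDS codes are more expensive. Array codes built from shifts and XORs~\cite{BR93,EVENODD} use on the order of $r=n-k$ XORs per data bit. The same is true of zigzag-decodable codes~\cite{SG13}, which also store a few extra bits. Reed--Solomon codes can be encoded and erasure-decoded with $O(\log n)$ field operations per symbol~\cite{LCH14}. For fixed $r$ and $n\to\infty$, the best count we know of is $\lfloor\log_2 r\rfloor+1$ XORs per data bit~\cite{YLHL23}. Superconcentrators give MDS encoders with $O(n)$ operations over a sufficiently large field~\cite{Valiant77,Li23}. However, a general multiplication in such a field is not known to take a bounded number of XORs per bit, and these works provide no decoder of the same cost.

Cheaper codes have been obtained by giving up the MDS property. The codes of Alon, Edmonds and Luby~\cite{AEL95,AL96} come within $\varepsilon$ of the Singleton bound with $O(\varepsilon^{-4})$ operations per bit. For random erasures, a gap $\varepsilon$ to capacity is reached with $O(\log(1/\varepsilon))$ operations per bit in~\cite{LMSS01}, and with a bounded number in~\cite{PSU05} by means of punctured bits. None of these constructions reaches gap zero.

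The main result of this paper, Theorem~\ref{thm:main}, is that exactly MDS codes can be encoded and erasure-decoded with $O(1)$ XORs per stored bit, uniformly in $n$, $k$ and the erasure pattern. The construction is deterministic and the packet length is polynomial in $n$. To our knowledge, no MDS family with bounded encoding and decoding cost was known for any packet length. The constant and the exponent that we obtain are large, so the result determines the order of the complexity and is not a practical design.

Our codes are coupled codes with punctured bits. Unlike in~\cite{ARS18}, a storage node holds a part of every spatial position, so that all positions see the same erasure pattern. Several ingredients are borrowed. Decoding shifted sums from one end is the zigzag idea of~\cite{SG13}; shifted sums have also been used recently for tree codes~\cite{Yank25}. Staggered delays go back to diagonal interleaving~\cite{Forney71}. Weights that single out one term of a determinant appear in~\cite{MVV87}, and the associated potentials in~\cite{Murota}. Guessing a few bits and solving for them afterwards is as in~\cite{RU01}. Spreading short codes over the nodes pseudorandomly is due to~\cite{AEL95}. Our contribution is to show that coupling makes the decoder as cheap as the sparse graph for all patterns simultaneously, and that this can be done with no loss of rate and with polynomial delays.

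The paper is organized as follows. Section~\ref{sec:prelim} defines the cost measure and the coupled codes, and states the main theorem. Section~\ref{sec:analysis} analyzes the decoder and gives MDS codes with long packets. Section~\ref{sec:group} reduces the packet size. Section~\ref{sec:general} treats burst channels, short packets and node repair, and Section~\ref{sec:concl} concludes.

\section{Preliminaries \& Motivation}
\label{sec:prelim}

\subsection{Notation}
We write $[n]=\{1,\ldots,n\}$ and $t^+=\max\{t,0\}$. Logarithms are binary. Every $O(\cdot)$ hides an absolute constant, and ``large'' means larger than an absolute constant.

\subsection{Array Codes and Their Cost}
\label{sec:cost}

An \emph{array code} with $n$ nodes and \emph{packet size} $\ell$ is an $\F_2$-linear subspace of $(\F_2^\ell)^n$. It is an $[n,k]$ \emph{MDS code} if its projection on any $k$ nodes is a bijection onto $(\F_2^\ell)^k$. We allow $k=0$ and $k=n$.

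A \emph{program} is a straight-line sequence of two-input XORs on bits. Copying a bit and using the constant $0$ are free. An MDS code has \emph{cost} at most $c$ if, for every set $S$ of $k$ nodes, some program with at most $cn\ell$ XORs computes the codeword from the packets in $S$. Systematic encoding is the case $S=[k]$. A family of codes is \emph{explicit} if the program for a given $S$ can be written down deterministically in time polynomial in $n$ and $\ell$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $n\ge2$ and $0\le k\le n$, there is an explicit $[n,k]$ MDS code with packet size at most $n^C$ and cost at most $C$.
\end{theorem}

\begin{remark}
The cost is optimal up to the constant. Let $2\le k<n$. The stored bits are nonzero and pairwise distinct linear functions of the data, so the encoder needs at least $(n-k)\ell$ XORs. Every data bit must enter an XOR, so it needs at least $k\ell/2$. Hence the cost is at least $1/3$.
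\end{remark}

We use three standard facts.

\emph{Interleaving.} The direct sum of $T$ copies of a code has packet size $T\ell$ and the same cost. In particular, with $T=n^{O(1)}$ copies in Theorem~\ref{thm:main}, the whole decoder runs in time linear in the codeword length, including the time to construct its program.

\emph{Duality.} Suppose that the codewords of an MDS code satisfy $x_{S^c}=Gx_S$. Then the dual codewords satisfy $y_S=G^{\mathsf T}y_{S^c}$. Transposing a program adds at most one XOR per output~\cite[Ch.~13]{BCS}. So the dual of an explicit $[n,k]$ MDS code of cost $c$ is an explicit $[n,n-k]$ MDS code of cost at most $c+1$.

\emph{Reed--Solomon (RS) codes.} These are explicit MDS codes with $\ell=\lceil\log n\rceil$ and cost $O(\log^4n)$. Indeed, fast interpolation and evaluation take $O(n\log^3n)$ field operations~\cite[Ch.~10]{GG}. Once $S$ is fixed, each operation on the data is an addition or a multiplication by a constant, and takes at most $\ell^2$ XORs.

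\subsection{The Spatially-Coupled Code}

A \emph{base graph} has a set $V$ of constraint nodes (CNs) and a set $E$ of edges. The CN $v$ has $n_v$ sockets and carries an $[n_v,k_v]$ MDS code $\mathcal C_v$ of cost at most $c_v$. All these codes have the same packet size $\ell_0$. An edge $e$ joins two sockets of different CNs, its \emph{tail} and its \emph{head}, and has an integer \emph{delay} $d_e\ge0$. Each socket lies on at most one edge. The sockets on edges are punctured, and the others are \emph{stored}. Put
\[
\Lambda=\sum_{v\in V}c_vn_v,\qquad B=\ell_0\sum_{e\in E}d_e .
\]
Let $L$ be the smallest number of the form $2\cdot3^j$ with $L\ge(B+2)^2$. Thus $L\le3(B+2)^2$. The trinomial $\phi(z)=z^L+z^{L/2}+1$ is irreducible over $\F_2$~\cite[Thm.~1.1.28]{vL}, so $\K=\F_2[z]/(\phi)$ is a field.

A \emph{configuration} assigns to each socket a symbol
\[
x=\sum_{\tau=0}^{L-1}x[\tau]z^\tau\in\K^{\ell_0},\qquad x[\tau]\in\F_2^{\ell_0},
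\]
subject to two conditions:
\begin{itemize}
\item[(i)] for every $v$ and $\tau$, the coefficients $x[\tau]$ on the sockets of $v$ form a codeword of $\mathcal C_v$;
\item[(ii)] on every edge $e$, the tail symbol $x$ and the head symbol $x'$ satisfy $x'=z^{d_e}x$.
\end{itemize}
The \emph{coupled code} consists of the restrictions of the configurations to the stored sockets.

The index $\tau$ is the spatial position (SP). Away from the ends of the chain, $e$ joins its tail in SP $\tau$ to its head in SP $\tau+d_e$. With $z^L+1$ in place of $\phi$, this would be an ordinary tail-biting chain.

\subsection{Motivation}

Let two erased packets $x$ and $x'$ be seen only through two checks. If both checks give $x+x'$, we have a stopping set of size two, the structure that dominates the error floor in~\cite{ARS18}. Suppose instead that the second check gives the polynomial $x+zx'$, with no reduction. Its constant term is $x[0]$. The first check then reveals $x'[0]$, the second reveals $x[1]$, and so on, at one XOR per bit. The cycle has become a path because its signed delays do not sum to zero.

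To turn this observation into Theorem~\ref{thm:main}, we have to open the relevant cycles for every erasure pattern at once. We also have to close the chain without storing any extra bit, and to keep the delays polynomial.

\section{Erasure Analysis of the Coupled Code}
\label{sec:analysis}

\subsection{The Two-Pass Decoder}

Let $S$ be the set of stored sockets that survive. A \emph{plan} for $S$ chooses $k_v$ sockets of each CN $v$, called its \emph{inputs}. Each input must belong to $S$, or else lie on an edge whose other end is not an input. Such an edge is \emph{used}. We direct it towards the input, from its \emph{source} to its \emph{destination}. Its signed delay $\tilde d_e$ is $d_e$ if the source is the tail, and $-d_e$ otherwise.

The plan is \emph{causal} if there are real numbers $\pi_v$, $v\in V$, such that
\begin{equation}\label{eq:causal}
\pi_u<\pi_v+\tilde d_e
\end{equation}
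for every used edge $e$ directed from $u$ to $v$. We call $S$ \emph{tight} if $\sum_vk_v=|S|+|E|$. A plan uses every edge and every socket of $S$ exactly when $S$ is tight.

\begin{theorem}\label{thm:decode}
If $S$ has a causal plan, then the symbols on $S$ determine the configuration, and a program with at most $(2\Lambda+1)\ell_0L$ XORs computes it. If $S$ is also tight, then every assignment of symbols to $S$ extends to a configuration.
\end{theorem}

\begin{proof}
Drop condition (ii) on the unused edges, and let $y$ denote the symbols on the inputs that lie in $S$. We show that the relaxed system has exactly one solution for every $y$, and we compute this solution. This proves the theorem, since nothing is dropped when $S$ is tight.

\emph{Step 1: there is exactly one solution.} The code $\mathcal C_v$ is MDS. So condition (i) says that the remaining symbols of $v$ are obtained from its inputs by a binary matrix. Let $\xi$ be the vector over $\K$ that lists the source symbols of the used edges. The destination symbol of $e$ is $z^{\tilde d_e}$ times its source symbol. Hence the relaxed system is equivalent to
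\[
\xi=AD\xi+Gy .
\]
Here $A$ and $G$ are binary, and $D$ is diagonal with entry $z^{\tilde d_e}$ on the $\ell_0$ coordinates of $e$. The block of $A$ in row $e'$ and column $e$ is zero unless $e$ enters the CN that $e'$ leaves.

As a Laurent polynomial over $\F_2$,
\[
\det(I+AD)=\sum_T\det(A_{T,T})\prod_{i\in T}D_{ii},
\]
where $T$ ranges over the sets of coordinates. If $T\neq\emptyset$ and $\det(A_{T,T})\ne0$, then some permutation of $T$ meets only nonzero entries of $A$. Each of its cycles is a closed directed walk along used edges. Summing \eqref{eq:causal} along such a walk shows that its total signed delay is positive. So the term of $T$ has degree between $1$ and $B$. The determinant is therefore a polynomial with constant term $1$ and degree at most $B<L$. It is nonzero in $\K$, as required.

\emph{Step 2: one pass.} Consider a used edge with delay $d\le L/2$, tail symbol $x$ and head symbol $x'$. We have $z^{L+i}=z^{L/2+i}+z^i$ in $\K$. So $x'=z^dx$ holds if and only if there are $\sigma[0],\ldots,\sigma[d-1]\in\F_2^{\ell_0}$ with
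\begin{align}
x[L-d+i]&=\sigma[i], && 0\le i<d, \label{eq:a}\\
x'[i]&=\sigma[i], && 0\le i<d, \label{eq:b}\\
x'[\tau+d]+x[\tau]&=\sigma[\tau+d-\tfrac L2], && 0\le\tau<L-d, \label{eq:c}
\end{align}
where $\sigma[i]=0$ outside $0\le i<d$. Let $\sigma$ collect these bits over all used edges. There are at most $B$ of them.

Given $y$ and an arbitrary guess for $\sigma$, visit the pairs $(v,\tau)$ in increasing order of $\tau+\pi_v$. At each pair, apply the program of $\mathcal C_v$ to the coefficients in SP $\tau$ of the inputs of $v$. We check that these coefficients are available. An input in $S$ is read from $y$. Now let the input lie on an edge $e$ directed from $u$ to $v$, and put $\tau'=\tau-\tilde d_e$. If $\tau'$ is outside $\{0,\ldots,L-1\}$, the coefficient is read from $\sigma$ by \eqref{eq:a} or \eqref{eq:b}. Otherwise, \eqref{eq:c} gives it from a coefficient computed at $(u,\tau')$. That pair was visited earlier, because $\tau'+\pi_u<\tau+\pi_v$ by \eqref{eq:causal}.

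\emph{Step 3: finding $\sigma$.} After the pass, all equations hold except possibly \eqref{eq:a} on edges whose source is the tail, and \eqref{eq:b} on edges whose source is the head. The discrepancies in these equations form a vector $Py+Q\sigma$, where $P$ and $Q$ are binary and $Q$ is square. Suppose that $Q\sigma=0$. Then the pass with $y=0$ and this $\sigma$ produces a solution. By Step~1 the solution is zero, and so $\sigma=0$ by \eqref{eq:a}. Hence $Q$ is invertible.

The decoder runs one pass with $\sigma=0$ to obtain $Py$. It sets $\sigma=Q^{-1}Py$ and runs a second pass. A pass, together with its discrepancies, takes at most $\Lambda\ell_0L+2B$ XORs. The product with $Q^{-1}$ takes at most $B^2$. The bound follows from $B^2+4B\le L$.
\end{proof}

Given the plan, the numbers $\pi_v$ and the programs of the CNs, this program can be written down in time polynomial in $\ell_0$, $L$ and the size of the base graph. The matrix $Q$ is found by running the pass on unit vectors.

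\subsection{Worst-Case Saturation}

For $U\subseteq V$, let $S(U)$ be the set of sockets of $S$ at CNs of $U$. Let $E(U)$ be the set of edges with at least one end in $U$.

\begin{theorem}\label{thm:sat}
Let the delays be $1,2,4,\ldots,2^{|E|-1}$ in any order. For every set $S$ of stored sockets, the following are equivalent:
\begin{itemize}
\item[(a)] $\sum_{v\in U}k_v\le|S(U)|+|E(U)|$ for all $U\subseteq V$;
\item[(b)] $S$ has a causal plan;
\item[(c)] the symbols on $S$ determine the configuration.
\end{itemize}
\end{theorem}

\begin{proof}
Theorem~\ref{thm:decode} shows that (b) implies (c).

Suppose that (a) fails for $U$. Set all symbols outside $U$ to zero. Condition (i) leaves a space of dimension $\ell_0\sum_{v\in U}k_v$ over $\K$. Condition (ii) and vanishing on $S$ impose at most $\ell_0(|E(U)|+|S(U)|)$ linear equations. So a nonzero configuration vanishes on $S$, and (c) fails.

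Now assume (a). By Hall's theorem, we can give each $v$ a set of $k_v$ incident elements of $S\cup E$, with no element given twice. This is a plan. Among all plans, choose one that maximizes the sum of the signed delays of the used edges.

Reversing a simple directed cycle of used edges exchanges one input at each CN of the cycle, and gives another plan. It also negates the signed delays on the cycle. By maximality, the total signed delay of the cycle is nonnegative. A signed sum of distinct powers of two is nonzero, so the total is at least $1$.

Give each used edge the length $\tilde d_e-1/(|V|+1)$. No directed cycle then has negative length. Let $\pi_v$ be the minimum length of a directed walk that starts at $v$, the empty walk included. For a used edge $e$ from $u$ to $v$, we get $\pi_u\le\pi_v+\tilde d_e-1/(|V|+1)$. This gives \eqref{eq:causal}.
\end{proof}

\begin{remark}
The dimension count in this proof applies to any delays and to any linear local codes of the same dimensions. So one coupled code recovers all sockets from every set $S$ from which any linear code on the same base graph could do so.
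\end{remark}

\subsection{MDS Codes with Long Packets}

An $n$-\emph{superconcentrator} is a directed acyclic graph with $n$ entrances of in-degree zero and $n$ exits of out-degree zero, in which any $t$ entrances are joined to any $t$ exits by $t$ vertex-disjoint paths. There are explicit $n$-superconcentrators with $O(n)$ vertices and arcs~\cite{GabberGalil}.

\begin{proposition}\label{prop:base}
For all $0\le k\le n$, there is an explicit $[n,k]$ MDS code with cost $O(1)$ and packet size $2^{O(n)}$.
\end{proposition}

\begin{proof}
Take such a superconcentrator and let $\ell_0=1$. Replace each vertex by a single parity-check CN and a repetition CN, joined by an edge. Replace each arc by an edge from the repetition CN of its first vertex to the parity CN of its second vertex. Add a stored socket to the parity CNs of $k$ entrances, and to the repetition CNs of $n-k$ exits. These $n$ sockets are the storage nodes. The local codes are MDS and have cost at most $1$. Hence $\Lambda=O(n)$ and $|E|=O(n)$. Use the delays of Theorem~\ref{thm:sat}.

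First let $S$ consist of the $k$ entrance sockets. Direct all edges along the superconcentrator. Then each parity CN has all sockets but one as inputs, and each repetition CN has one input. This is a plan that uses every edge and all of $S$. It follows that every set of $k$ stored sockets is tight.

For any other such set $S$, the number of erased entrance sockets equals the number of surviving exit sockets. Join these entrances to these exits by vertex-disjoint paths, and reverse the paths. Each CN on a path exchanges one input for another. In particular, the erased entrance sockets stop being inputs and the surviving exit sockets become inputs. This is a plan for $S$, so condition (a) holds.

By Theorems~\ref{thm:sat} and~\ref{thm:decode}, the coupled code is MDS with cost at most $(2\Lambda+1)/n=O(1)$. Its packet size is $L=2^{O(n)}$. The maximizing plan can be found by trying all $2^{|E|}\le L$ orientations, so the code is explicit.
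\end{proof}

\section{Effects of Grouping on the Packet Size}
\label{sec:group}

We now reduce length $n$ to length $(\log n)^{O(1)}$. The nodes are sampled into many small groups, each protected by a short MDS code. Some groups lose more than their share of symbols and others lose less. An MDS code cannot waste a single equation, so the whole surplus has to be passed to the groups with a deficit. The typical imbalance is small enough to be carried by an RS code at negligible cost. Large imbalances are rare, and they are carried by two codes of extreme rate. The delays make this exchange exact.

\subsection{Two Auxiliary Constructions}

\begin{lemma}\label{lem:extreme}
If $1\le h\le N^{1/4}$, there are explicit $[N,N-h]$ and $[N,h]$ MDS codes with cost $O(1)$ and packet size $N^{O(1)}$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:extreme}.
\end{proof}

\begin{lemma}\label{lem:groups}
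Let $n$ be large and $p=\lceil\log n\rceil$. In time $n^{O(1)}$, one can list $J=n^{O(1)}$ tuples in $[n]^g$, where $p^4\le g\le p^{O(1)}$, with the following properties.
\begin{itemize}
\item[(a)] Every element of $[n]$ occurs exactly $Jg/n$ times in total.
\item[(b)] For every $T\subseteq[n]$, the fraction of entries that lie in $T$ is within $2p^{-4}$ of $|T|/n$ for all but at most $J^{1/4}/g$ of the tuples.
\end{itemize}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:groups}.
\end{proof}

\subsection{Reduction to Short Codes}

\begin{proposition}\label{prop:reduce}
Let $n$ be large and let $g$ be as in Lemma~\ref{lem:groups}. Suppose that there is an explicit $[2g,g]$ MDS code with cost $c$ and packet size $\ell'$. Then for every $k$ there is an explicit $[n,k]$ MDS code with cost $4c+O(1)$ and packet size at most $(\ell')^3n^{O(1)}$.
\end{proposition}

\begin{proof}
Put $\rho=1-k/n$, $\eta=2p^{-4}$, $h=\lfloor J^{1/4}\rfloor$, and
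\[
a=\max\{0,\lfloor(\rho-\eta)g\rfloor\},\quad
b=\min\{g,\lceil(\rho+\eta)g\rceil\}.
\]
Then $a\le\rho g\le b$ and $b-a\le2\eta g+2\le6g/p^4$.

\emph{Step 1: the base graph.} For each tuple $j\in[J]$, take a CN that carries the $[2g,g]$ code. It has $g$ stored sockets, which are placed on the storage nodes listed in the tuple. Its other $g$ sockets are the tails of edges, called links $1,\ldots,g$. Link $i$ has delay $(h+2)i$.

There are three more CNs, $H_-$, $H_0$ and $H_+$. Link $i$ has its head at $H_-$ if $i\le a$, at $H_0$ if $a<i\le b$, and at $H_+$ if $i>b$. There are also $h$ edges with tail at $H_-$ and head at $H_0$, with delays $1,\ldots,h$, and $h$ edges of the same kind from $H_+$ to $H_0$. The three CNs carry the following codes.
\begin{center}
\begin{tabular}{cccc}
CN & Length & Dimension & Code\\ \hline
$H_-$ & $Ja+h$ & $h$ & Lemma~\ref{lem:extreme}\\
$H_0$ & $J(b-a)+2h$ & $Jb-\rho Jg+h$ & RS\\
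$H_+$ & $J(g-b)+h$ & $J(g-b)$ & Lemma~\ref{lem:extreme}
\end{tabular}
\end{center}
The number $\rho Jg=(n-k)Jg/n$ is an integer. Since $a\le\rho g\le b$, the dimension of $H_0$ lies between zero and its length. If $a=0$ or $b=g$, the code at $H_-$ or $H_+$, respectively, is trivial. Otherwise its length is at least $J$, and Lemma~\ref{lem:extreme} applies. By interleaving, all codes have a common packet size $\ell_0\le\ell'n^{O(1)}$.

\emph{Step 2: a causal plan.} Erase any $n-k$ storage nodes. Let $m_j$ be the number of erased sockets of CN $j$, and put
\[
f_-=\sum_j(a-m_j)^+,\qquad f_+=\sum_j(m_j-b)^+ .
\]
Lemma~\ref{lem:groups}(a) gives $\sum_jm_j=\rho Jg$. By Lemma~\ref{lem:groups}(b), each of the sums $f_\pm$ has at most $J^{1/4}/g$ nonzero terms, and each term is at most $g$. Hence $f_\pm\le h$. Define
\begin{gather*}
\pi_{H_0}=0,\quad \pi_{H_-}=h-f_-+\tfrac12,\quad \pi_{H_+}=f_++\tfrac12,\\
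\pi_j=(h+2)m_j+h+1 .
\end{gather*}
Consider an edge $e$ with tail at $u$ and head at $v$. Direct it from $u$ to $v$ if $\pi_u-\pi_v<d_e$, and from $v$ to $u$ if $\pi_u-\pi_v>d_e$. In both cases \eqref{eq:causal} holds. Take as inputs all surviving stored sockets and all destinations. We check that no tie occurs and that every CN has the right number of inputs.

For $H\in\{H_-,H_0,H_+\}$ we have $0\le\pi_H\le h+\frac12$. Therefore
\[
(h+2)m_j<\pi_j-\pi_H<(h+2)(m_j+1).
\]
So links $1,\ldots,m_j$ enter CN $j$ and the other links leave it. Together with its $g-m_j$ surviving sockets, CN $j$ has $g$ inputs.

The CN $H_-$ receives $f_-$ links. It also receives from $H_0$ the edges with delays $1,\ldots,h-f_-$, so it has $h$ inputs. It sends the other $f_-$ edges to $H_0$.

The CN $H_+$ receives $J(g-b)-f_+$ links. It also receives from $H_0$ the edges with delays $1,\ldots,f_+$, so it has $J(g-b)$ inputs. It sends the other $h-f_+$ edges to $H_0$.

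Finally, $H_0$ receives from CN $j$ the links $i$ with $\max\{a,m_j\}<i\le b$. There are $b-m_j-(a-m_j)^++(m_j-b)^+$ of these. So the number of inputs of $H_0$ is
\begin{multline*}
(Jb-\rho Jg-f_-+f_+)+f_-+(h-f_+)\\
=Jb-\rho Jg+h ,
\end{multline*}
which is its dimension, whatever the erasure pattern.

We have found a causal plan that uses every edge and every surviving socket. By Theorem~\ref{thm:decode}, the coupled code is an $[n,k]$ MDS code. It is explicit, because the plan and the local codes are.

\emph{Step 3: cost and packet size.} The CNs $j\in[J]$ contribute $2cJg$ to $\Lambda$. The CNs $H_\pm$ contribute $O(Jg)$. The code at $H_0$ has length $O(Jg/p^4)=n^{O(1)}$ and cost $O(p^4)$, so it also contributes $O(Jg)$. There are $Jg$ stored sockets. Hence the cost is at most
\[
\frac{2\Lambda+1}{Jg}=4c+O(1).
\]
The delays sum to $n^{O(1)}$, so $L\le\ell_0^2n^{O(1)}$. The packet size is $(Jg/n)\ell_0L\le(\ell')^3n^{O(1)}$.
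\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For bounded $n$, use an RS code. For large $n$, Proposition~\ref{prop:reduce} reduces the problem to a length $n_1=(\log n)^{O(1)}$. This length is also large, since $n_1\ge2\log^4n$. A second application reduces it to $n_2=(\log\log n)^{O(1)}$. For length $n_2$, Proposition~\ref{prop:base} gives cost $O(1)$ and packet size $2^{O(n_2)}\le n$. After the two reductions, the cost is still $O(1)$ and the packet size is $n^{O(1)}$.
\end{proof}

\section{Analysis of More General Failure Models}
\label{sec:general}

\subsection{Block Erasures and Bursts}

Transmit the $n$ packets one after the other, so that the rate is $k/n$. As in~\cite{ARS18}, we consider a channel that erases each packet independently with probability $q$, and a channel that erases one burst starting at an arbitrary bit.

\begin{corollary}
Let $0<k<n$. On the first channel, the code of Theorem~\ref{thm:main} has block erasure probability
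\[
P_{\rm B}=\sum_{i>n-k}\binom ni q^i(1-q)^{n-i},
\]
and no array code with the same $n$ and rate does better. On the second channel, it corrects every burst of at most $(n-k-1)\ell+1$ bits, while no code of the same length and rate corrects a burst of more than $(n-k)\ell$ bits.
\end{corollary}
\begin{proof}
Any $k$ packets determine the codeword, and fewer than $k\ell$ bits cannot. A burst of at most $(n-k-1)\ell+1$ bits meets at most $n-k$ packets.
\end{proof}

\subsection{Short Packets}

If a small gap to the Singleton bound is allowed, the packet size need not grow with $n$. The next result replaces the cost $O(\varepsilon^{-4})$ of~\cite{AL96} by an absolute constant. The construction follows~\cite{AL96,GI05}, with our codes as components.

\begin{theorem}
For all $1\le k\le n$ and $0<\varepsilon\le\frac12$, there is an explicit array code with $n$ nodes, packet size $\ell\le\varepsilon^{-O(1)}$ and dimension at least $(k-\varepsilon n)\ell$. It is encoded, and decoded from any $k$ nodes, with $O(n\ell)$ XORs.
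\end{theorem}

\begin{proof}
We use two known objects. The first is the code of~\cite{AEL95,AL96} at one fixed gap. It maps $n$ bits linearly to $n$ packets of $O(1)$ bits. It is encoded, and decoded after the loss of any $\gamma_0n$ packets, with $O(n)$ XORs, where $\gamma_0>0$ is absolute.

The second, for $0<\gamma\le\frac12$, is an explicit $\Delta$-regular bipartite multigraph on $n+n$ vertices, with $1/\gamma\le\Delta\le\gamma^{-O(1)}$ and normalized second singular value at most $\gamma^2$. It is obtained by powering a constant-degree expander~\cite{HLW}. Chebyshev's inequality gives the following property.
\begin{itemize}
\item[($*$)] If a set $T$ has density $\theta$ on one side, then at most $\gamma^2\theta n$ vertices on the other side have more than $(\theta+\gamma)\Delta$ edges into $T$.
\end{itemize}
Let $\gamma$ be a sufficiently small constant multiple of $\varepsilon$. We may assume that $k>\varepsilon n$, since otherwise the zero code will do.

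\emph{Outer code.} Place data packets on the edges of the graph. Each of the $2n$ vertices computes $\lceil2\gamma\Delta\rceil$ parity packets from its $\Delta$ edges, using Theorem~\ref{thm:main}. Encode all these parities with interleaved copies of the fixed-gap code. Block $i$ consists of the data at left vertex $i$ and packet $i$ of this encoding. The outer rate is $1-O(\gamma)$.

Suppose that at most $\gamma n\le\gamma_0n$ blocks are lost. First recover all parities. The unknown edges all meet a set $T$ of density $\theta\le\gamma$ on one side. Decode the vertices on the other side that have at most $2\gamma\Delta$ edges into $T$. By ($*$), the edges that remain unknown all meet a set of density at most $\gamma^2\theta$ on that side. Repeating this step recovers all data, and no vertex has to be decoded twice.

\emph{Inner code.} Cut block $i$ into $\kappa=\lfloor(k/n-\gamma)\Delta\rfloor$ packets. Encode them with a $[\Delta,\kappa]$ code from Theorem~\ref{thm:main}, and send the results along the edges of left vertex $i$. The right vertices are the storage nodes. If $k$ nodes survive, ($*$) shows that all but $\gamma^2n$ blocks keep at least $\kappa$ packets. The outer code recovers the other blocks.

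The rate is at least $(k/n-2\gamma)(1-O(\gamma))\ge k/n-\varepsilon$. Each stage handles $O(n\ell)$ bits at $O(1)$ XORs per bit. Interleaving meets all divisibility requirements with $\ell=\Delta^{O(1)}$.
\end{proof}

\subsection{Repair of a Single Node}

To rebuild one node of an $[n,n-r]$ MDS code, at least $(n-1)\ell/r$ bits must be downloaded from the others~\cite{Dimakis10}. The coupled-layer construction~\cite{YeBarg17,LTT18,Clay18} meets this bound. We recall it in order to check that it preserves constant cost.

\begin{corollary}
For $2\le r<n$, there is an explicit $[n,n-r]$ MDS code with cost $O(1)$ and packet size $\ell\le r^{\lceil n/r\rceil}n^{O(1)}$ in which any node is rebuilt by reading $\ell/r$ bits from each other node, using $O(1)$ XORs per bit read.
\end{corollary}

\begin{proof}
Assume that $n=rt$. The general case follows by shortening, which at most doubles the cost. Index the nodes by $(i,j)\in[r]\times[t]$. For each layer $w\in[r]^t$, take a codeword $U(\cdot\,;w)$ of the code in Theorem~\ref{thm:main}, interleaved so that its packet size is even.

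Node $(i,j)$ stores one packet $X(i,j;w)$ per layer. If $i=w_j$, this packet is $U(i,j;w)$. Otherwise, pair $(i,j;w)$ with $(w_j,j;w')$, where $w'$ is $w$ with its $j$th entry replaced by $i$. The two packets $U$ and the two packets $X$ of a pair form a codeword of an interleaved $[4,2]$ RS code. So any two of the four determine the others, and the map from $U$ to $X$ is a bijection.

After $r$ erasures, process the layers in increasing order of the number of $j$ for which node $(w_j,j)$ is erased. Consider a surviving node $(i,j)$ with $i\ne w_j$. If $(w_j,j)$ survives, both packets $X$ of the pair are known. If not, layer $w'$ has already been decoded. In both cases $U(i,j;w)$ is known. Thus layer $w$ can be decoded, and the code is MDS with cost $O(1)$.

To rebuild $(i_0,j_0)$, read the layers with $w_{j_0}=i_0$. For $j\ne j_0$, pairs stay within these layers. This gives $n-r$ packets $U$ in each such layer, and hence all of them, including $U(i_0,j_0;w)=X(i_0,j_0;w)$. For $i\ne i_0$, the packets $U(i,j_0;w)$ and $X(i,j_0;w)$ give $X(i_0,j_0;w')$. This covers all layers of the lost node.
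\end{proof}

\section{Conclusions}
\label{sec:concl}

We have shown that optimal protection against block erasures needs only a constant number of XORs per stored bit, for every length and dimension. Spatial coupling lets the decoder solve a sparse system at about twice the cost of evaluating its constraints. Closing the chain modulo an irreducible trinomial removes the rate loss of termination.

Three questions remain open. Our packets have polynomial size, whereas RS codes need only $\lceil\log n\rceil$ bits, and we do not know whether constant cost is possible for exactly MDS codes with polylogarithmic packets. We have treated only erasures, and have no efficient algorithm for locating errors in these codes. Finally, the smallest possible value of the constant is unknown.

\appendices

\section{Proof of Lemma~\ref{lem:extreme}}
\label{app:extreme}

By duality, it suffices to construct the $[N,N-h]$ code. For bounded $N$ use an RS code. Let $N$ be large and put $\lambda=\lceil\log N\rceil$.

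\emph{Step 1: a cheap binary matrix.} We construct a binary $m\times N$ matrix $W$, with $m\le h\lambda^{O(1)}$, such that any $h$ columns are linearly independent and multiplication by $W$ takes $O(N)$ XORs.

Expander codes~\cite{SS96} provide absolute constants $D_0\ge2$ and $\delta>0$ with the following property. For every large $M$, there is an explicit binary $\lfloor M/2\rfloor\times M$ matrix with column weights at most $D_0$ whose kernel has no nonzero vector of weight at most $\delta M$. (Start from a family of sufficiently high rate, delete columns, and add zero rows.)

Apply $t=\lceil5\log\lambda\rceil$ such matrices in succession. This takes at most $2D_0N$ XORs, and the final length is $N'=\lfloor N/2^t\rfloor\le N/\lambda^5$. Put $h'=hD_0^t\le h\lambda^{O(1)}$. Since $h\le N^{1/4}$ and $N$ is large, $h'\le\delta N'$. So a nonzero vector of weight at most $h$ stays nonzero at every step, and ends with weight at most $h'$.

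Regard its $N'$ bits as field elements, and compute the syndrome with respect to a systematic $[N',N'-h']$ RS code. The syndrome is nonzero, because this code has distance $h'+1$. It has at most $h'\lambda$ bits and takes $O(N'\lambda^5)=O(N)$ XORs. Let $W$ be the composite map. Add zero rows so that $m$ has the form $2\cdot3^j$, which at most triples $m$.

\emph{Step 2: the code.} We combine $W$ with a Moore matrix, as in~\cite{Gab85,GHJY14}. Let $\beta_1,\ldots,\beta_m$ be a basis of $\F_{2^m}$ over $\F_2$, and put $\alpha_i=\sum_uW_{ui}\beta_u$. The code consists of all $x\in\F_{2^m}^N$ with
\[
\sum_{i=1}^N\alpha_i^{2^s}x_i=0,\qquad s=0,\ldots,h-1 .
\]
Any $h$ of the $\alpha_i$ are linearly independent over $\F_2$, so their Moore determinant is nonzero. Hence this is an $[N,N-h]$ MDS code with packet size $m$.

Squaring is additive and $W$ is binary. Therefore, for every vector $x$,
\[
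\sum_i\alpha_i^{2^s}x_i=\sum_u\beta_u^{2^s}(Wx)_u .
\]
To decode, set the $h$ erased packets to zero and compute $Wx$ with $O(Nm)$ XORs. The $hm$ erased bits are a fixed linear function of the $m^2$ bits of $Wx$. This function is found by Gaussian elimination and takes at most $hm^3$ XORs to apply. Since $hm^2\le N^{3/4}\lambda^{O(1)}\le N$, the total is $O(Nm)$. \hfill$\square$

\section{Proof of Lemma~\ref{lem:groups}}
\label{app:groups}

A map $\mathrm{Ext}:\{0,1\}^\nu\times\{0,1\}^d\to\{0,1\}^m$ is a $(\kappa,\epsilon)$-extractor if its output is within total variation distance $\epsilon$ of uniform whenever its first argument has min-entropy at least $\kappa$ and its second is independent and uniform. For all $\kappa\le\nu$ and $\epsilon>0$, there are explicit extractors with $m\ge\kappa/2$ and $d=O(\log(\nu/\epsilon))$~\cite[Thm.~1.5]{GUV09}. We use one as a sampler, following~\cite{Zuck97}.

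Take $\nu=24p$, $\kappa=4p$ and $\epsilon=p^{-4}$. Truncate the output to $2p$ bits and read it as an integer. Put $g=2^d=p^{O(1)}$, adding unused seed bits if necessary so that $g\ge p^4$. Identify $[n]$ with $\mathbb Z_n$. For each $x\in\{0,1\}^{24p}$ and $u\in\mathbb Z_n$, list the tuple
\[
\big(\mathrm{Ext}(x,y)+u \bmod n\big)_{y\in\{0,1\}^d}.
\]
Then $J=n2^{24p}$. Property (a) holds because $u$ ranges over all of $\mathbb Z_n$.

Fix $T$ and $u$. Let $T_u$ be the set of integers $0\le i<2^{2p}$ with $(i+u)\bmod n\in T$. Its density is within $n2^{-2p}\le1/n\le p^{-4}$ of $|T|/n$. Consider the $x$ for which the fraction of $y$ with $\mathrm{Ext}(x,y)\in T_u$ exceeds this density by more than $p^{-4}$. There are fewer than $2^{4p}$ of them, since otherwise the uniform distribution on them would contradict the extractor property. The same holds for downward deviations.

Summing over $u$, at most $n2^{4p+1}\le2^{5p+1}$ tuples are exceptional. For large $n$ we have $g\le2^{p-1}$. So this number is at most $2^{6p}/g\le J^{1/4}/g$, which proves (b). \hfill$\square$

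\begin{thebibliography}{99}

\bibitem{FZ99} A.~J. Felstr\"om and K.~S. Zigangirov, ``Time-varying periodic convolutional codes with low-density parity-check matrix,'' \emph{IEEE Trans. Inform. Theory}, vol.~45, 1999.

\bibitem{KRU11} S.~Kudekar, T.~Richardson, and R.~Urbanke, ``Threshold saturation via spatial coupling: Why convolutional LDPC ensembles perform so well over the BEC,'' \emph{IEEE Trans. Inform. Theory}, vol.~57, 2011.

\bibitem{KRU13} S.~Kudekar, T.~Richardson, and R.~Urbanke, ``Spatially coupled ensembles universally achieve capacity under belief propagation,'' \emph{IEEE Trans. Inform. Theory}, vol.~59, 2013.

\bibitem{Qiu26} M.~Qiu, X.~Wu, P.~Kang, L.~Yang, and J.~Yuan, ``Recent advances in spatially coupled codes: Overview and outlook,'' arXiv:2605.11542, 2026.

\bibitem{Iyengar10} A.~Iyengar, M.~Papaleo, G.~Liva, P.~Siegel, J.~Wolf, and G.~Corazza, ``Protograph-based LDPC convolutional codes for correlated erasure channels,'' in \emph{Proc. IEEE ICC}, 2010.

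\bibitem{Jule13} A.~Jule and I.~Andriyanova, ``Performance bounds for spatially-coupled LDPC codes over the block erasure channel,'' in \emph{Proc. IEEE ISIT}, 2013.

\bibitem{UlHassan14} N.~Ul~Hassan, M.~Lentmaier, I.~Andriyanova, and G.~Fettweis, ``Improving code diversity on block-fading channels by spatial coupling,'' in \emph{Proc. IEEE ISIT}, 2014.

\bibitem{ARS18} V.~Aref, N.~Rengaswamy, and L.~Schmalen, ``Finite-length analysis of spatially-coupled regular LDPC ensembles on burst-erasure channels,'' \emph{IEEE Trans. Inform. Theory}, vol.~64, 2018, arXiv:1611.08267.

\bibitem{BR93} M.~Blaum and R.~M. Roth, ``New array codes for multiple phased burst correction,'' \emph{IEEE Trans. Inform. Theory}, vol.~39, 1993.

\bibitem{EVENODD} M.~Blaum, J.~Brady, J.~Bruck, and J.~Menon, ``EVENODD: An efficient scheme for tolerating double disk failures in RAID architectures,'' \emph{IEEE Trans. Comput.}, vol.~44, 1995.

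\bibitem{SG13} C.~W. Sung and X.~Gong, ``A ZigZag-decodable code with the MDS property for distributed storage systems,'' in \emph{Proc. IEEE ISIT}, 2013.

\bibitem{LCH14} S.-J. Lin, W.-H. Chung, and Y.~S. Han, ``Novel polynomial basis and its application to Reed--Solomon erasure codes,'' in \emph{Proc. IEEE FOCS}, 2014.

\bibitem{YLHL23} L.~Yu, S.-J. Lin, H.~Hou, and Z.~Li, ``Reed--Solomon coding algorithms based on Reed--Muller transform for any number of parities,'' \emph{IEEE Trans. Comput.}, vol.~72, 2023.

\bibitem{Valiant77} L.~G. Valiant, ``Graph-theoretic arguments in low-level complexity,'' in \emph{Proc. MFCS}, 1977.

\bibitem{Li23} Y.~Li, ``Secret sharing on superconcentrator,'' arXiv preprint, 2023.

\bibitem{AEL95} N.~Alon, J.~Edmonds, and M.~Luby, ``Linear time erasure codes with nearly optimal recovery,'' in \emph{Proc. IEEE FOCS}, 1995.

\bibitem{AL96} N.~Alon and M.~Luby, ``A linear time erasure-resilient code with nearly optimal recovery,'' \emph{IEEE Trans. Inform. Theory}, vol.~42, 1996.

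\bibitem{LMSS01} M.~Luby, M.~Mitzenmacher, M.~A. Shokrollahi, and D.~Spielman, ``Efficient erasure correcting codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~47, 2001.

\bibitem{PSU05} H.~D. Pfister, I.~Sason, and R.~Urbanke, ``Capacity-achieving ensembles for the binary erasure channel with bounded complexity,'' \emph{IEEE Trans. Inform. Theory}, vol.~51, 2005.

\bibitem{Yank25} T.~Yankovitz, ``CHS-alike $1/O(\log\log n)$-rate tree codes from elementary binary shifts,'' ECCC Report TR25-167, 2025.

\bibitem{Forney71} G.~D. Forney, Jr., ``Burst-correcting codes for the classic bursty channel,'' \emph{IEEE Trans. Commun. Technol.}, vol.~19, 1971.

\bibitem{MVV87} K.~Mulmuley, U.~Vazirani, and V.~Vazirani, ``Matching is as easy as matrix inversion,'' \emph{Combinatorica}, vol.~7, 1987.

\bibitem{Murota} K.~Murota, \emph{Matrices and Matroids for Systems Analysis}. Springer, 2000.

\bibitem{RU01} T.~Richardson and R.~Urbanke, ``Efficient encoding of low-density parity-check codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~47, 2001.

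\bibitem{BCS} P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi, \emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem{GG} J.~von~zur Gathen and J.~Gerhard, \emph{Modern Computer Algebra}, 3rd~ed. Cambridge University Press, 2013.

\bibitem{vL} J.~H. van Lint, \emph{Introduction to Coding Theory}, 3rd~ed. Springer, 1999.

\bibitem{GabberGalil} O.~Gabber and Z.~Galil, ``Explicit constructions of linear-sized superconcentrators,'' \emph{J. Comput. Syst. Sci.}, vol.~22, 1981.

\bibitem{GI05} V.~Guruswami and P.~Indyk, ``Linear-time encodable/decodable codes with near-optimal rate,'' \emph{IEEE Trans. Inform. Theory}, vol.~51, 2005.

\bibitem{HLW} S.~Hoory, N.~Linial, and A.~Wigderson, ``Expander graphs and their applications,'' \emph{Bull. Amer. Math. Soc.}, vol.~43, 2006.

\bibitem{Dimakis10} A.~G. Dimakis, P.~B. Godfrey, Y.~Wu, M.~J. Wainwright, and K.~Ramchandran, ``Network coding for distributed storage systems,'' \emph{IEEE Trans. Inform. Theory}, vol.~56, 2010.

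\bibitem{YeBarg17} M.~Ye and A.~Barg, ``Explicit constructions of optimal-access MDS codes with nearly optimal sub-packetization,'' \emph{IEEE Trans. Inform. Theory}, vol.~63, 2017.

\bibitem{LTT18} J.~Li, X.~Tang, and C.~Tian, ``A generic transformation to enable optimal repair in MDS codes for distributed storage systems,'' \emph{IEEE Trans. Inform. Theory}, vol.~64, 2018.

\bibitem{Clay18} M.~Vajha \emph{et al.}, ``Clay codes: Moulding MDS codes to yield an MSR code,'' in \emph{Proc. USENIX FAST}, 2018.

\bibitem{SS96} M.~Sipser and D.~Spielman, ``Expander codes,'' \emph{IEEE Trans. Inform. Theory}, vol.~42, 1996.

\bibitem{Gab85} E.~M. Gabidulin, ``Theory of codes with maximum rank distance,'' \emph{Probl. Inform. Transm.}, vol.~21, 1985.

\bibitem{GHJY14} P.~Gopalan, C.~Huang, B.~Jenkins, and S.~Yekhanin, ``Explicit maximally recoverable codes with locality,'' \emph{IEEE Trans. Inform. Theory}, vol.~60, 2014.

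\bibitem{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan, ``Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes,'' \emph{J. ACM}, vol.~56, 2009.

\bibitem{Zuck97} D.~Zuckerman, ``Randomness-optimal oblivious sampling,'' \emph{Random Struct. Algorithms}, vol.~11, 1997.

\end{thebibliography}
\end{document}
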